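# Minimum Spanning Forests in Sublogarithmic Time in the Broadcast Congested Clique

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a randomized algorithm that computes a minimum spanning forest in the broadcast congested clique in $O(\sqrt{\log n\log\log n})$ rounds with high probability, using messages of $O(\log n)$ bits.

The best previous bound was the $O(\log n)$ of Borůvka's algorithm. In 2017 Jurdziński and Nowicki reached $O(\log n/\log\log n)$ rounds for the unweighted problem, but to our knowledge it remained open whether weighted graphs admit any sublogarithmic algorithm. We show that they do, and our bound also improves the unweighted one almost quadratically.

For single-bit messages, we give a randomized algorithm that computes a spanning forest of an unweighted graph in $O(\log n)$ rounds. This matches the lower bound of Pai and Pemmaraju up to a constant factor.

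The single-bit algorithm uses the beep waves that Ghaffari and Haeupler designed for leader election in radio networks.

## 1 Introduction

This paper shows that a minimum spanning forest (MSF) can be computed in the broadcast congested clique in far fewer rounds than Borůvka's algorithm takes.

In this model, each of $n$ nodes knows its own edges in an input graph. In every round, each node sends one message of $b$ bits, which all nodes receive. The model is denoted $\mathrm{BCC}(b)$, and the standard bandwidth is $b=\Theta(\log n)$.

Borůvka's algorithm fits the model directly. Every node announces its lightest edge leaving its current component, and the number of unfinished components halves. This takes $O(\log n)$ rounds. When nodes may send different messages to different receivers, a long line of work has reduced the MSF complexity to $O(1)$ [17, 10, 9, 15, 23]. Those algorithms gather many edges at one node, which broadcasting does not allow. In the broadcast model, Jurdziński and Nowicki [14] computed connected components in $O(\log n/\log\log n)$ rounds. Their algorithm is free to choose which edges to merge along. For the MSF, where the weights remove this freedom, they state only Borůvka's bound. This leaves a basic question: *can the MSF be computed in $o(\log n)$ rounds of $\mathrm{BCC}(\log n)$?*

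We answer it positively, with an algorithm that takes $O(\sqrt{\log n\log\log n})$ rounds.

Our algorithm resembles the leader election algorithm of Ghaffari and Haeupler [8], which also avoids a logarithmic number of halving steps. They sample a few *candidates*, grow *clusters* around them, and hold short *debates* on the overlay graph of the clusters. A debate thins the overlay to a small average degree. It then resolves the low-degree candidates and lets the rare high-degree ones survive. We give a similar step for weighted graphs, which we also call a debate. It takes three rounds and reduces the number of active nodes by a factor polynomial in the current degree bound.

A second tool of [8] is the *beep wave*, which grows clusters at a cost of one bit per hop. We use it to determine the randomized complexity of connected components in $\mathrm{BCC}(1)$. The known bounds were $O(\log^2 n/\log\log n)$, by simulating [14], and $\Omega(\log n)$ [24]. The lower bound already holds for unions of cycles, and Pai and Pemmaraju suggested that dense graphs might yield a stronger one. We show that $O(\log n)$ rounds suffice on all graphs.

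## 2 Related Work

### 2.1 Spanning Forests in the Broadcast Model

**One round.** The sketches of Ahn, Guha and McGregor [1] give a spanning forest in one round with $O(\log^3 n)$-bit messages. This size is optimal [21, 26]. Private-coin protocols [12], protocols with tiny error [25] and deterministic protocols [13] have also been studied. Cutting these sketches into $O(\log n)$-bit messages is slower than Borůvka's algorithm.

**Many rounds.** Montealegre and Todinca [20] solve connectivity in $O(r)$ rounds with $O(n^{1/r}\log n)$-bit messages. The closest work to ours is that of Jurdziński and Nowicki [14]. For a parameter $s$, they deactivate components whose nodes see fewer than $s$ other components, and these nodes later announce $s$ edges each. The total is $O(s+\log n/\log s)$ rounds. We keep their idea of postponing low-degree nodes. We extend it to weighted graphs, and we process the postponed edges in time nearly logarithmic in $s$.

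### 2.2 Techniques from Earlier Work

Contracting a graph, sampling its edges and discarding the edges made redundant by the sample is the method of Karger, Klein and Tarjan [16]. Our edge-scanning arguments are variants of theirs. Sampling a few edges per node was analyzed for unweighted graphs by Holm et al. [12]. Counting the changes of a minimum random rank comes from Cohen [5]. The union bound over connected sets is familiar from graph shattering [3].

Our beep waves start with the random head starts of Miller, Peng and Xu [18]. Elkin and Neiman [7] used such clusterings for spanners, and Hiraoka, Kitamura and Izumi [11] used them for spanning trees in hybrid networks. We also use Awerbuch's ball growing [2] and two graph reconstruction results [4, 19], which we recall with proofs in Section 3.3.

## 3 Preliminaries

### 3.1 Network Model

The input is a simple undirected graph $G=(V,E)$ with $V=\{1,\dots,n\}$. Edge weights $w(e)$ are integers of $O(\log n)$ bits. We break ties by the endpoints, so all weights are distinct. Each node knows $n$, its ID, its neighbors and the weights of its edges. As usual in this model, local computation is unrestricted.

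Logarithms are to base 2, $\lambda=\lceil\log n\rceil$, and $n$ is sufficiently large. A *word* has $O(\log n)$ bits. To *announce* an edge is to broadcast its endpoints and weight, which takes one word. "With high probability" (w.h.p.) means with probability at least $1-n^{-c}$ for any desired constant $c$. Hidden constants may depend on $c$. Each subroutine uses fresh randomness and is stopped when its round budget runs out.

We describe the algorithms with shared randomness. This costs only one word, by Newman's argument [22]. There are $2^{\mathrm{poly}(n)}$ inputs, so by Hoeffding's inequality and a union bound there is a fixed list of $\mathrm{poly}(n)$ random strings such that using a uniform member of the list adds at most $n^{-c}$ to the error on every input. Node 1 chooses a member and broadcasts its index.

### 3.2 The Spanning Forest Problem

At the end, every node must know $\mathrm{MSF}(G)$. In the unweighted problem, all nodes must know the same spanning forest.

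#### 3.2.1 Settled Edges

We identify a subgraph with its edge set. Information is *public* if all nodes know it. A subgraph is *visible* if each node knows which of its own edges belong to it. An orientation is visible if both endpoints of each edge know its direction.

A set $A$ *settles* an edge $e$ if the endpoints of $e$ are joined by a path in $A$ whose edges all weigh at most $w(e)$. The sets $A$ and $\mathrm{MSF}(A)$ settle the same edges.

**Fact 3.1.** *Let $A\subseteq H$, and let $H'$ consist of the edges of $H$ that $A$ does not settle. Then $\mathrm{MSF}(H)=\mathrm{MSF}(A\cup\mathrm{MSF}(H'))$.*

*Proof.* Every edge of $H$ outside $A\cup \mathrm{MSF}(H')$ is the heaviest edge of a cycle in $H$. ∎

During a procedure on a visible graph $H$, an edge of $H$ is *open* if the edges announced in that procedure do not settle it. The open edges form a visible graph, and by Fact 3.1 it suffices to find their MSF.

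#### 3.2.2 Lower Bounds

Pai and Pemmaraju [24] prove that computing connected components in $\mathrm{BCC}(1)$ takes $\Omega(\log n)$ rounds, even for algorithms with a small constant error probability. They prove the same bound for deciding connectivity when nodes do not initially know their neighbors' IDs. Our single-bit algorithm also works in that variant, since all IDs can be broadcast in $O(\log n)$ rounds.

### 3.3 Reconstructing Sparse Graphs

The *$k$-core* of a graph is its largest subgraph of minimum degree at least $k$.

**Lemma 3.2** (after [4]). *Let $K$ be visible and $1\le k<n$. In $O(k)$ rounds of $\mathrm{BCC}(\log n)$, the node set of the $(k+1)$-core of $K$ becomes public. So do all edges of $K$ outside this core, with their weights.*

*Proof.* Fix a prime $P\in(n,2n]$. Each node $v$ broadcasts its degree and the sums $\sum_{u\in N_K(v)}u^j \bmod P$ for $j=1,\dots,k$. By Newton's identities, these determine any neighborhood of size at most $k$. Everyone repeatedly takes the smallest node of remaining degree at most $k$, recovers its remaining edges, and deletes it, updating its neighbors' degrees and sums. What remains is the core. Each deleted node then announces the at most $k$ edges recovered from it. ∎

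**Lemma 3.3** (after [19]). *Let $\mathcal F$ be a public family of graphs on subsets of $V$ that is closed under induced subgraphs. Suppose that it has at most $2^{Cs\lambda}$ members on each set of $s$ nodes, for a constant $C$. Then a visible graph $K\in\mathcal F$ on $V$ can be made public, w.h.p., with one word per node.*

*Proof.* Each node $v$ broadcasts $h_v(N_K(v))$, where the $h_v$ are independent shared random functions with $\lceil C+c+2\rceil\lambda$ output bits.

Let $K'\ne K$ be another member on $V$, and let $S$ be the set of nodes whose neighborhoods differ in the two graphs. The graphs agree on every pair with an endpoint outside $S$. Hence $K'$ is determined by $S$ and $K'[S]\in\mathcal F$, and there are at most $n^s2^{Cs\lambda}$ choices with $|S|=s$. Each matches all broadcasts with probability at most $2^{-(C+c+2)\lambda s}$. Summing over $s$, the graph $K$ is the only match with probability at least $1-n^{-c}$. ∎

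## 4 Our Results and Their Overview

We prove two theorems.

**Theorem 4.1.** *There is a randomized algorithm in $\mathrm{BCC}(\log n)$ that w.h.p. computes the minimum spanning forest of any weighted $n$-node graph in*
$$O\big(\sqrt{\log n\,\log\log n}\big)$$
*rounds.*

**Theorem 4.2.** *There is a randomized algorithm in $\mathrm{BCC}(1)$ that w.h.p. computes a spanning forest of any $n$-node graph in $O(\log n)$ rounds.*

Together with the lower bound of [24], the second theorem gives a tight bound.

**Corollary 4.3.** *The randomized round complexity of connected components in $\mathrm{BCC}(1)$ is $\Theta(\log n)$.*

### 4.1 The Debate

We measure progress by the out-degree of a visible orientation of the open edges. Suppose that it is at most $\Delta$. A debate involves a public set $U$ of *active* nodes. Let $H$ consist of the edges that are open at the start of the debate and have both endpoints in $U$.

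> **Debate$(U,\Delta)$**
>
> **Candidates.** Each node of $U$ becomes a candidate independently with probability $\Delta^{-1/2}$, using shared randomness. Each candidate starts a cluster.
>
> **Clustering.** Each other node of $U$ announces its lightest $H$-edge to a candidate, if it has one, and joins that candidate's cluster.
>
> **Thinning the overlay.** Each node of $U$ announces a uniformly random out-edge in $H$, if it has one. We call this edge its *pick*.
>
> **Elimination.** Each node of $U$ that now has at most $\Delta^{3/4}$ open edges in $H$ says so and *retires* from $U$.

The reason this works is that the overlay has only about $|U|/\sqrt\Delta$ vertices, while all $|U|$ nodes contribute picks. The proof is short, so we give it now.

**Lemma 4.4.** *The expected number of nodes that remain active after a debate is at most $6|U|\Delta^{-1/4}$.*

*Proof.* Let $\theta(v)$ be the weight of the edge by which $v$ joins a cluster. Set $\theta(v)=-\infty$ for candidates and $\theta(v)=+\infty$ for unclustered nodes. Call an edge $\{u,v\}\in H$ *early* if its weight is at most $\max\{\theta(u),\theta(v)\}$, and *late* otherwise.

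Going through the edges of $v$ by increasing weight, each leads to a candidate independently with probability $\Delta^{-1/2}$. So in expectation at most $\sqrt\Delta$ of them weigh at most $\theta(v)$. The expected number of early edges is therefore at most $|U|\sqrt\Delta$.

Now condition on the candidates, and let $z$ be their number. Both endpoints of a late edge are clustered, and each is a candidate or is attached to one by a lighter announced edge. Scan the late edges by increasing weight, maintaining a forest $\Phi$ on the clusters that is initially empty. Treat an edge $e$ with tail $v$ as follows.

1. If the clusters of its endpoints are connected in $\Phi$, skip $e$.
2. Otherwise, if $v$ has already supplied an edge to $\Phi$, call $e$ *wasted*.
3. Otherwise, *test* whether $e$ is the pick of $v$, and add it to $\Phi$ if so.

A skipped edge is settled, because the edges of $\Phi$ and the clustering edges between them form a lighter announced path. Given the earlier tests, each test succeeds with probability at least $1/\Delta$. At most $z$ tests succeed, so the expected number of tests is at most $\Delta z$. Each success accounts for at most $\Delta$ wasted edges, so at most $\Delta z$ edges are wasted.

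Since $\mathbb E[z]=|U|/\sqrt\Delta$, in expectation at most $3|U|\sqrt\Delta$ edges of $H$ remain open. Every node that stays active is incident to more than $\Delta^{3/4}$ of them. ∎

After $O(\log n/\log\Delta)$ debates all nodes have retired. The order of retirement then gives an orientation of out-degree at most $\Delta^{3/4}$. Repeating this reaches any target out-degree $D$ in $O(\log n/\log D)$ rounds.

### 4.2 From Small Out-Degree to the Forest

Announcing all remaining edges would take $D$ rounds. We instead compute the MSFs of nested random samples whose rates rise from $1/D$ to $1$, by a factor of $\log n$ at each step. Only edges not settled by the previous sample matter.

Our main tool here is an overlay lemma, which we apply twice per step. The first application orients these edges with polylogarithmic out-degree. The second reduces their *maximum* degree to polylogarithmic, using three announcements. Such a graph can be solved in $O((\log\log n)^2)$ rounds. The total is
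$$O\Big(\frac{\log n}{\log D}+\log D\cdot\log\log n\Big),$$
and balancing the two terms gives Theorem 4.1.

### 4.3 A Debate via Beeps

With single-bit messages we can afford only a constant number of words. We therefore grow clusters by beep waves and hold a single debate on them. The edges that survive form a graph of polylogarithmic degree whose balls grow slowly. Its sparse subgraphs have short descriptions, so Lemma 3.3 reconstructs each of them with one word. A constant number of such subgraphs suffices.

## 5 Minimum Spanning Forest with Logarithmic Messages

This section proves Theorem 4.1. All rounds are rounds of $\mathrm{BCC}(\log n)$.

### 5.1 Reducing the Out-Degree

**Lemma 5.1.** *Let $6^8\le D\le n$. After $O(\log n/\log D)$ rounds, w.h.p. the open edges of $G$ have a visible orientation of out-degree at most $D$.*

*Proof.* Start with $\Delta=n$ and orient the edges by IDs. While $\Delta>D$, run the following *stage*.

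Set $U=V$ and hold $t=\lceil 8(c+1)\log n/\log\Delta\rceil$ debates, all with the current orientation. Since $\Delta\ge6^8$, Lemma 4.4 shows that each debate multiplies $\mathbb E|U|$ by at most $\Delta^{-1/8}$. So $U$ ends up empty with probability at least $1-n^{-c}$.

Now orient each open edge away from the endpoint that retired first, breaking ties by ID. When a node retired, it had at most $\Delta^{3/4}$ open edges to nodes active in that debate. These include all its new out-edges, because a settled edge never reopens. We may thus replace $\Delta$ by $\Delta^{3/4}$.

A stage takes $O(\log n/\log\Delta)$ rounds. The ratio $\log n/\log \Delta$ grows by a factor of $4/3$ per stage and is at most $\log n/\log D$ in the last one. The costs form a geometric series. ∎

### 5.2 The Overlay Lemma

We state the lemma abstractly, since it has three uses.

There are at most $n$ *vertices*, ranked by a uniformly random permutation, and at most $n^2$ *players*. Player $j$ has a set $L_j$ of vertices, its *contacts*, and a weight $w_j(u)$ for each $u\in L_j$. These weights need not be distinct.

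Each player produces at most one *link*, independently of the other players and of the ranks. A link of $j$ is a pair $\{u,u'\}$ of distinct contacts, and its weight is $\max\{w_j(u),w_j(u')\}$. We assume that $j$ produces each such pair with probability at least $\rho$.

For a threshold $\tau$, consider the graph of links of weight at most $\tau$. Let $\mathrm{lead}(u,\tau)$ be the smallest rank in the component of $u$ in this graph. It is nonincreasing in $\tau$. A contact $u$ of player $j$ is *beaten* if some $u'\in L_j$ satisfies
$$\mathrm{lead}(u',\tau)<\mathrm{lead}(u,\tau)\qquad\text{for }\tau=\max\{w_j(u),w_j(u')\}.$$

**Lemma 5.2.** *W.h.p., every vertex is a beaten contact of only $O(\rho^{-1}\log^2 n)$ players.*

*Proof.* It suffices to consider thresholds that occur as contact weights. There are at most $n^3$ of them.

*One threshold.* Fix the ranks, a vertex $u$ and a threshold $\tau$. Call a player *$(u,\tau)$-torn* if it has contacts $u$ and $u'$, both of weight at most $\tau$, with $\mathrm{lead}(u',\tau)<\mathrm{lead}(u,\tau)$.

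Explore the components at threshold $\tau$ by breadth-first search, starting each new search at the unexplored vertex of smallest rank. The components are then explored in increasing order of their leads. To process a vertex $y$, reveal one at a time the outcomes of all unrevealed players that have $y$ as a contact of weight at most $\tau$. After this, all links at $y$ of weight at most $\tau$ are known.

Call such a revelation a *trial* if $y\ne u$ and the player also has $u$ as a contact of weight at most $\tau$. The trial *succeeds* if the player produces the link $\{y,u\}$. Given the past, this has probability at least $\rho$, and it places $u$ in the component being explored.

Every torn player is revealed during the search of a component that precedes the component of $u$. So it gives a trial there, and all trials in those components fail. If $k$ players are torn, the first $k$ trials therefore fail, which has probability at most $(1-\rho)^k$. By a union bound, w.h.p. only $O(\rho^{-1}\log n)$ players are $(u,\tau)$-torn, for every $u$ and $\tau$.

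*Few thresholds matter.* Now fix the links instead. List the vertices in the order in which they join the component of $u$ as $\tau$ grows, breaking ties without regard to ranks. Each value of $\mathrm{lead}(u,\cdot)$ is a prefix minimum of the ranks in this list. Position $i$ is a prefix minimum with probability $1/i$, independently of the other positions. By a Chernoff bound, w.h.p. $\mathrm{lead}(u,\cdot)$ takes $O(\log n)$ values, for every $u$. For each value, call the largest threshold at which it is taken *critical* for $u$.

Suppose that the contact $u$ of player $j$ is beaten by $u'$ at threshold $\tau$. Let $\tau^*\ge\tau$ be the critical threshold with $\mathrm{lead}(u,\tau^*)=\mathrm{lead}(u,\tau)$. Then
$$\mathrm{lead}(u',\tau^*)\le\mathrm{lead}(u',\tau)<\mathrm{lead}(u,\tau^*),$$
so $j$ is $(u,\tau^*)$-torn. Summing over the critical thresholds of $u$ proves the lemma. ∎

The first use turns a bound on the out-degree into a bound on the degree.

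**Lemma 5.3.** *Let $K$ be a visible graph with a visible orientation of out-degree at most $a$. After three rounds, w.h.p. the open edges of $K$ form a graph of maximum degree $O(a^2\log^2n)$.*

*Proof.* Each node $v$ is a player. Its contacts are the heads of its out-edges, weighted by those edges. It announces two independent uniformly random out-edges, if it has any. If their heads differ, they form its link. Thus we can take $\rho=1/a^2$. With shared ranks, the function $\mathrm{lead}$ is public. In the third round, $v$ announces its lightest out-edge to an unbeaten contact, if there is one. Call this edge $(v,u)$.

Let $(v,u')$ be another out-edge to an unbeaten contact, and let $\tau$ be its weight. Neither of $u,u'$ beats the other, so $\mathrm{lead}(u,\tau)=\mathrm{lead}(u',\tau)$. They are therefore connected by links of weight at most $\tau$. Each such link stands for two announced edges of weight at most $\tau$. Together with $(v,u)$, these edges settle $(v,u')$.

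Hence the head of every open edge is a beaten contact of its tail. Lemma 5.2 bounds the in-degree of the open edges by $O(a^2\log^2 n)$, and their out-degree is at most $a$. ∎

### 5.3 The Sampling Ladder

Let $H$ be visible and let $D,x\ge2$. The *ladder with start $D$ and ratio $x$* is defined as follows. Shared randomness gives each edge an independent uniform label in $[0,1]$. For $i=0,\dots,\lceil\log_xD\rceil$, let $H_i$ consist of the edges of $H$ with label at most $\min\{1,x^i/D\}$. The last of these graphs is $H$. Define
$$K_0=H_0,\qquad K_i=\{e\in H_i:\ \mathrm{MSF}(H_{i-1})\text{ does not settle }e\}\quad(i\ge1).$$

Once $\mathrm{MSF}(H_{i-1})$ is public, $K_i$ is visible. By Fact 3.1, $\mathrm{MSF}(H_i)$ is determined by $\mathrm{MSF}(H_{i-1})$ and $\mathrm{MSF}(K_i)$. So we obtain $\mathrm{MSF}(H)$ by computing $\mathrm{MSF}(K_0),\mathrm{MSF}(K_1),\dots$ in order.

Conditioned on $H_i$, each of its edges lies in $H_{i-1}$ independently with probability at least $1/x$. This gives two sparsity properties.

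**Lemma 5.4.** *Suppose that $H$ has a visible orientation of out-degree at most $D$. Then w.h.p. each $K_i$ has an orientation of out-degree $O(x\log^2n)$, which is visible as soon as $K_i$ is.*

*Proof.* For $K_0$, keep the given orientation and apply a Chernoff bound.

For $i\ge1$, condition on $H_i$. Let each edge $e\in H_i$ be a player whose contacts are its two endpoints, both with weight $w(e)$. It produces its link exactly when $e\in H_{i-1}$, so we can take $\rho=1/x$. The function $\mathrm{lead}$ is determined by the shared ranks and $\mathrm{MSF}(H_{i-1})$.

The endpoints of an edge $e\in K_i$ lie in different components at threshold $w(e)$. So exactly one of them is a beaten contact of $e$. Orient $e$ away from that endpoint and apply Lemma 5.2. ∎

**Lemma 5.5.** *Suppose that $H$ has maximum degree at most $D\le\mathrm{poly}(n)$. There is a constant $C$ such that w.h.p. the following holds for every $i$ and every node set $S$ with $H[S]$ connected:*
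$$|K_i[S]|\le Cx\,(|S|\log D+\log n).$$

*Proof.* Fix $S$, put $s=|S|$, and let $m\ge6xs$ be an integer. We claim that $|K_i[S]|\ge m$ has probability at most $e^{-m/(8x)}$.

For $i=0$, the number of edges is binomial with mean at most $s$, and a Chernoff bound gives probability at most $2^{-m}$.

For $i\ge1$, condition on $H_i$. Scan $H_i[S]$ by increasing weight, maintaining a forest that is initially empty. If an edge joins two different trees, test whether it lies in $H_{i-1}$, and add it if so. An untested edge is settled by $H_{i-1}$, so every edge of $K_i[S]$ is tested. Each test succeeds with conditional probability at least $1/x$, and fewer than $s$ tests succeed. Thus $|K_i[S]|\ge m$ requires fewer than $m/(2x)$ successes among the first $m$ tests. A Chernoff bound proves the claim.

A connected set of size $s$ can be traversed by a walk of $2(s-1)$ steps, so there are at most $nD^{2s}$ such sets. Take $m=\lceil Cx(s\log D+\log n)\rceil$ with $C$ large, and apply a union bound over $S$ and $i$. ∎

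### 5.4 Graphs of Polylogarithmic Degree

**Lemma 5.6.** *The MSF of a visible graph of maximum degree at most $\lambda^9$ can be made public in $O((\log\log n)^2)$ rounds, w.h.p.*

*Proof.* Use the ladder with start $D=\lambda^9$ and ratio $2$. It has $O(\log\log n)$ steps. At step $i$, apply Lemma 3.2 to $K_i$ with $k=\lceil8C\log D\rceil$, where $C$ is the constant of Lemma 5.5. This takes $O(\log\log n)$ rounds. All edges outside the $(k+1)$-core become public, and the core becomes visible.

A component of the core with $s$ nodes has more than $ks/2\ge4Cs\log D$ edges. By Lemma 5.5 it has at most $2C(s\log D+\log n)$ edges. Hence $s<\log n$. Borůvka's algorithm, run on the core alone, therefore finds its MSF in $O(\log\log n)$ rounds. This forest and the edges outside the core determine $\mathrm{MSF}(K_i)$. ∎

### 5.5 The Complete Algorithm

*Proof of Theorem 4.1.* Let $D=2^{\sqrt{\log n/\log\log n}}$. Apply Lemma 5.1, and let $H$ be the graph of the edges left open. Run the ladder on $H$ with start $D$ and ratio $\lambda$. At step $i$, compute $\mathrm{MSF}(K_i)$ as follows.

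1. Orient $K_i$ with out-degree $O(\lambda^3)$, by Lemma 5.4.
2. Apply Lemma 5.3 to $K_i$. Its open edges then have maximum degree $O(\lambda^8)\le\lambda^9$.
3. Compute the MSF of these open edges by Lemma 5.6, and obtain $\mathrm{MSF}(K_i)$ by Fact 3.1.

The ladder yields $\mathrm{MSF}(H)$, and Fact 3.1 then yields $\mathrm{MSF}(G)$. There are polylogarithmically many subroutine calls, so w.h.p. all of them succeed. The number of rounds is
$$O\Big(\frac{\log n}{\log D}\Big)+O\Big(\frac{\log D}{\log\log n}\Big)\cdot O\big((\log\log n)^2\big)=O\big(\sqrt{\log n\log\log n}\big).\qquad∎$$

## 6 Spanning Forest via Beeps

This section proves Theorem 4.2. The graph is now unweighted, and a word costs $O(\log n)$ rounds of $\mathrm{BCC}(1)$. We write $B_r(v)$ for the ball of radius $r$ around $v$.

### 6.1 Clustering

Each node $u$ draws an independent integer head start $\delta_u\ge0$ with $\Pr[\delta_u\ge j]=2^{-j}$. W.h.p. all head starts are at most $T=\lceil(c+1)\log n\rceil$.

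The waves run in rounds $0,\dots,T$. A node *beeps* by broadcasting a 1. Node $v$ beeps once, in round $T-\delta_v$ or in the round after one of its neighbors first beeps, whichever is earlier. Its beeping time is
$$t(v)=T-\max_u\,(\delta_u-\mathrm{dist}(u,v)).$$

If $t(v)=T-\delta_v$, then $v$ is a candidate. Otherwise $v$ announces an edge to a neighbor that beeped in round $t(v)-1$. These edges form public trees rooted at the candidates, which are our clusters. Beeping times increase by one along each tree edge, so the candidate of $v$ attains the maximum in the formula for $t(v)$.

**Lemma 6.1.** *W.h.p., for all $v$ and $r\ge0$, the ball $B_r(v)$ in $G$ meets $O(4^r\log n)$ clusters.*

*Proof.* Fix $v$ and $r\le n$. For $u$ in the component of $v$, put $X_u=\delta_u-\mathrm{dist}(u,v)$, and let $M=\max_uX_u$. If the cluster of a candidate $z$ contains a node $y\in B_r(v)$, then
$$X_z\ge\delta_z-\mathrm{dist}(z,y)-r=\max_u(\delta_u-\mathrm{dist}(u,y))-r\ge M-2r.$$
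So it suffices to count the nodes with $X_u\ge M-2r$.

Let $\gamma$ be a large constant. We may assume that the component has at least $\gamma\log n$ nodes. For an integer $j$, define $\mu(j)=\sum_u\Pr[X_u\ge j]$. Then $\mu(j-1)\le2\mu(j)$. Let $j^*$ be the largest integer with $\mu(j^*)\ge\gamma\log n$.

By independence, $\Pr[M<j^*]\le e^{-\mu(j^*)}\le n^{-\gamma}$. Moreover,
$$\mu(j^*-2r)\le2^{2r+1}\mu(j^*+1)<2^{2r+1}\gamma\log n.$$
By a Chernoff bound, w.h.p. only $O(4^r\log n)$ nodes have $X_u\ge j^*-2r$. A union bound over $v$ and $r$ finishes the proof. ∎

### 6.2 The Debate on the Clusters

Fix a clustering that satisfies Lemma 6.1. We apply Lemma 5.2 with the clusters as vertices and the nodes as players. The contacts of $v$ are the $O(\log n)$ clusters that meet $B_1(v)$, all with the same weight.

Node $v$ chooses two contacts independently and uniformly. It announces an edge into each, or its own ID if the choice is its own cluster. If the two contacts differ, they form its link. Thus $\rho=\Omega(1/\log^2n)$. Once the links are public, $v$ connects in the same way to a contact of smallest lead.

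Let $H$ be the visible graph of those edges of $G$ whose endpoints are still not connected by announced edges.

**Lemma 6.2.** *W.h.p., $H$ has maximum degree at most $\lambda^5$, and every ball of radius $r$ in $H$ has at most $4^r\lambda^6$ nodes.*

*Proof.* The unbeaten contacts of $v$ are those of smallest lead, so they lie in one component of the link graph. The clusters of such a component are connected by announced edges, and $v$ has connected itself to one of them. Hence, if $\{v,u\}\in H$, the cluster of $u$ is a beaten contact of $v$.

By Lemma 5.2, each cluster is a beaten contact of $O(\lambda^4)$ nodes. So at most $O(\lambda^4)$ nodes have an $H$-neighbor in any given cluster. This proves the degree bound.

Every node of an $H$-ball of radius $r\ge1$ around $v$, other than $v$, has an $H$-neighbor within distance $r-1$ of $v$ in $G$. These neighbors lie in $O(4^r\lambda)$ clusters by Lemma 6.1. The ball therefore has $O(4^r\lambda^5)$ nodes. ∎

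### 6.3 Decoding the Remaining Edges

Let $\mathcal F$ be the family of graphs on subsets of $V$ with the following two properties.

1. Every ball of radius $r$ has at most $4^r\lambda^6$ nodes, for all $r\ge0$.
2. Every set of $s$ nodes spans at most $s\lambda/\log\lambda$ edges, for all $s$.

This family is closed under taking subgraphs.

**Lemma 6.3.** *The family $\mathcal F$ has at most $2^{O(s\lambda)}$ members on any set of $s$ nodes.*

*Proof.* We encode a member with $O(s\lambda)$ bits. While nodes remain, choose one, $v$, and consider balls around it in the remaining graph. Take the smallest $r\ge0$ with $|B_{r+1}(v)|\le8|B_r(v)|$. Record $B_{r+1}(v)$ as a *bag*, and delete $B_r(v)$.

By minimality and property 1, $8^r\le|B_r(v)|\le4^r\lambda^6$. Hence $2^r\le\lambda^6$, and the bag has at most $4^{r+1}\lambda^6\le4\lambda^{18}$ nodes. The deleted sets are disjoint, so the bags have total size at most $8s$. Each edge lies in the bag recorded at the first deletion of one of its endpoints.

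List the members of all bags, using $O(\lambda)$ bits per entry. Assign each edge to one bag that contains it. Encode it by writing, after the entry of one endpoint, the position of the other endpoint in that bag. This takes $O(\log\lambda)$ bits per edge, including separators. By property 2, the total length is $O(s\lambda)$. ∎

*Proof of Theorem 4.2.* Build the clusters and hold the debate. This takes $T+1$ rounds of beeping and four words. Give each edge of the resulting graph $H$ a distinct weight determined by the IDs of its endpoints. Run the ladder on $H$ with start $D=\lambda^5$ and ratio $x=\lceil\sqrt\lambda\,\rceil$. It has at most eleven steps.

We claim that w.h.p. every $K_i$ lies in $\mathcal F$. Property 1 follows from Lemma 6.2, since $K_i\subseteq H$. For property 2, splitting a node set into its components in $H$ shows that it suffices to consider sets $S$ with $H[S]$ connected. Let $s=|S|$. If $s<\lambda^{3/4}$, then $S$ spans at most $s^2\le s\lambda^{3/4}$ edges. Otherwise Lemma 5.5 gives
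$$|K_i[S]|\le Cx(5s\log\lambda+\lambda)=O(s\lambda^{3/4}).$$
Both bounds are at most $s\lambda/\log\lambda$ for large $n$. This proves the claim.

By Lemmas 6.3 and 3.3, each $K_i$ in turn becomes public at a cost of one word. The weights are determined by the endpoints, so all nodes learn $\mathrm{MSF}(H)$. This forest and the announced edges connect the endpoints of every edge of $G$, and all nodes extract the same spanning forest from them. The algorithm uses $O(\log n)$ rounds of beeping and $O(1)$ words, which is $O(\log n)$ rounds in total. ∎

## 7 Conclusion

We have shown that the minimum spanning forest can be computed in $O(\sqrt{\log n\log\log n})$ rounds of the broadcast congested clique, which to our knowledge is the first sublogarithmic bound. We do not prove a matching lower bound, and the exact complexity in $\mathrm{BCC}(\log n)$ remains open.

With single-bit messages, connected components take $\Theta(\log n)$ rounds. For the MSF, simulating Theorem 4.1 gives $O(\log^{3/2}n\sqrt{\log\log n})$ single-bit rounds. Approaching $O(\log n)$ seems to require a form of beep waves that respects weights.

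Both algorithms are randomized, and it would be interesting to match them deterministically. Given shared randomness, the MSF algorithm needs only polynomial local computation. The decoding in Lemma 3.3 and the removal of shared randomness rely on exhaustive search, and efficient replacements for them would be useful.
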